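# Convergence of geodesic length and resonant weight shifts in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider first-passage percolation on $\mathbb Z^d$, $d\ge2$, with bounded i.i.d. weights whose minimum is subcritical and whose law has two atoms or an absolutely continuous component. In every direction, the normalized lengths of the shortest and the longest geodesic converge almost surely. The limits are the right and left derivatives of the shape function with respect to a common shift of the weights. This solves the length problem of Hammersley and Welsh for these laws, with no exceptional shifts. The two limits differ exactly when the atoms satisfy an integer relation with nonzero coefficient sum. For Bernoulli weights, the singular shifts are therefore precisely the rational ones. The same argument proves that the limit shape is strictly convex.

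## 1. Introduction

### 1.1. First-passage percolation and its limit shape

Attach i.i.d. nonnegative weights $t(e)$ to the nearest-neighbor edges of $\mathbb Z^d$. The passage time $T_{x,y}$ is the least total weight of a self-avoiding path from $x$ to $y$, and a minimizing path is a geodesic. The model is due to Hammersley and Welsh [HW]; see [ADH] for a survey. By subadditivity, $n^{-1}T_{0,x_n}\to\mu(\xi)$ when $x_n/n\to\xi$. The unit ball of the norm $\mu$ is the limit shape.

### 1.2. Differentiability and length of geodesics

The number of edges in a geodesic is not subadditive, and the question of its law of large numbers goes back to [HW]. Add a constant $b$ to every weight, and let $\mu_\xi(b)$ be the resulting value of $\mu(\xi)$. The normalized length converges to $\mu_\xi'(b)$ if this derivative exists [HW, SW, Kes80, Bat]. By concavity, this covers all but countably many $b$. It does not identify any particular one.

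Exceptional shifts do occur. Steele and Zhang [SZ] found one for planar Bernoulli weights. Krishnan, Rassoul-Agha and Seppäläinen [KRS] showed that two atoms always produce a dense set of them. They asked whether the extreme geodesic lengths converge to the one-sided derivatives at such shifts. They also asked whether $\mu_\xi$ is differentiable for laws with at most one atom [KRS, §§3.1–3.2].

### 1.3. Convergence at every shift

We answer both questions affirmatively, in all dimensions and directions, for the laws described in the abstract. We determine all singular shifts and prove strict convexity of the limit shape. These results follow from one statement, Theorem 8.1: all long, locally shortest, nearly optimal paths associated with a given supporting hyperplane have the same mean step. The same holds for locally longest paths.

The proof has three stages.

1. Given the geodesic and the weights off it, the weights on it form a height function with one-sided constraints. An entropy argument shows that this height function has polynomial fluctuations.
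2. This yields infinitely many scales at which the fluctuations have doubling geometry. At such scales, a slab contains an unusually fast straight geodesic with probability bounded below.
3. We insert that slab across a much longer optimal path. With probability bounded below, the long path meets the fast geodesic at two distant points and must copy its length between them.

### 1.4. Further literature

Bates [Bat] proved convergence of empirical measures along geodesics for dense classes of laws. Jacquet [Jac] showed that geodesics cross every local pattern a linear number of times, and used this to extend the singularity results of [KRS]. The "if" half of Theorem 2.2 comes from these two papers, [KRS] and [Jac].

Strict convexity and differentiability of the limit shape were proved in [OAI] for planar exponential weights. For planar last-passage percolation, see [JRS1] and the discussion in [JRS2]. We know of no published strict convexity theorem covering atoms or $d\ge3$.

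Several of our tools have precedents. Resampling near a geodesic is due to van den Berg and Kesten [BK93]. Taking convex hulls of cheap increments is an idea of Alexander [Ale]. Independent parallel trials, combined with counts of disjoint crossings, are used in [OAI], following [Kes80]. Lemma 4.1 is a greedy lattice animal bound [CGGK]. Lemma 5.1 is a variant of the classical "new better than used" property of passage times; see [BK85].

### 1.5. Organization of the paper

Section 2 states the results and Section 3 lists open problems. Section 4 collects tools and proves the fluctuation bound, using a lemma from Appendix A. Sections 5 and 6 construct the scales and the fast geodesic. Section 7 contains the insertion argument, and Section 8 proves the main theorems.

### 1.6. Notation and conventions

We write $|x|$ for the $\ell^1$ norm. A path $\pi$ has $|\pi|$ steps, displacement $\Delta\pi$ and passage time $T(\pi)$. Its subpaths are written $\pi[i,j]$ or $\pi[x,y]$. Points of $\mathbb R^d$ are rounded down when used as vertices. An edge lies in a set if both its endpoints do. Positive constants $c,C$ may change from line to line. Remarks end with $\triangle$.

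## 2. The model and the main results

### 2.1. Setting

Let $d\ge2$, $r_0=\operatorname{ess\,inf}t(e)\ge0$ and $M_0=\operatorname{ess\,sup}t(e)$. Let $p_c$ and $\vec p_c\ge p_c$ be the thresholds of ordinary and oriented bond percolation. We assume:

$$M_0<\infty;\tag{2.1}$$
$$\mathbb P\{t(e)=r_0\}<p_c\ \text{ if } r_0=0,\qquad \mathbb P\{t(e)=r_0\}<\vec p_c\ \text{ if } r_0>0;\tag{2.2}$$
$$\text{for some }w_0>0\text{, the laws of }t(e)\text{ and }t(e)+w_0\text{ are not mutually singular.}\tag{2.3}$$

Condition (2.3) holds if the law has two atoms or a nonzero absolutely continuous part.

Let $\underline L_{0,x}$ and $\overline L_{0,x}$ be the smallest and largest number of steps of a geodesic from $0$ to $x$. A superscript $(b)$ refers to the weights $t(e)+b$. For $b$ near $0$, geodesics exist and $\mu_\xi$ is finite and concave. Almost surely, whenever $x_n/n\to\xi$, we have $n^{-1}T^{(b)}_{0,x_n}\to\mu_\xi(b)$ and

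$$\mu_\xi'(b+)\le\liminf_n n^{-1}\underline L^{(b)}_{0,x_n}\le\limsup_n n^{-1}\overline L^{(b)}_{0,x_n}\le\mu_\xi'(b-).\tag{2.4}$$

For $r_0=0$, where the shifted weights can be negative, this is [KRS, Theorems 2.1 and 2.3]. For $r_0>0$ it follows in the same way from the usual shape theorem.

### 2.2. Geodesic length

**Theorem 2.1.** *Assume (2.1)–(2.3) and fix $\xi\ne0$. Almost surely, for every sequence with $x_n/n\to\xi$,*
$$\lim_n\frac{\underline L_{0,x_n}}n=\mu_\xi'(0+)\qquad\text{and}\qquad\lim_n\frac{\overline L_{0,x_n}}n=\mu_\xi'(0-).$$

Call a shift $b$ *resonant* if there are finitely many atoms $a_i$ of $t(e)$ and integers $n_i$ such that
$$\sum_i n_i(a_i+b)=0\qquad\text{and}\qquad\sum_i n_i\ne0 .$$

**Theorem 2.2.** *Assume (2.1), (2.3) and $\mathbb P\{t(e)=r_0\}<p_c$. Let $\xi\ne0$ and $b\ge-r_0$. Then $\mu_\xi$ fails to be differentiable at $b$ if and only if $b$ is resonant.*

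**Corollary 2.3.** *For weights in $\{0,1\}$ with $0<\mathbb P\{t(e)=0\}<p_c$, the function $\mu_\xi$ is differentiable at $b\ge0$ if and only if $b$ is irrational. Under the hypotheses of Theorem 2.2, if the law has at most one atom, then $\mu_\xi$ is continuously differentiable on $(-r_0,\infty)$.*

### 2.3. The limit shape

**Theorem 2.4.** *Under (2.1)–(2.3), the limit shape is strictly convex.*

**Remark 2.5.** Theorems 2.1 and 2.4 cover every finitely supported law that satisfies (2.2). A condition such as (2.2) is needed in Theorem 2.4, because a supercritical atom at $r_0>0$ produces flat edges [DL, Mar]. $\triangle$

## 3. Open problems

### 3.1. Other weight distributions

Our proof does not cover unbounded weights, or the singular laws that violate (2.3). Condition (2.3) enters only in Proposition 4.3. Can both restrictions be removed?

### 3.2. Fluctuations of the length

Do $\underline L_{0,x}$ and $\overline L_{0,x}$ satisfy central limit theorems? Our argument gives no rate of convergence.

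## 4. Regular paths and fluctuations along a geodesic

Assume (2.1)–(2.3). Fix a sign $\sigma\in\{+1,-1\}$ and a linear functional $p\le\mu$ with $p(v_0)=\mu(v_0)$ for some $v_0\neq0$. Constants may depend on $d$, the law and $p$. Put $C_p=\max_i|p(\mathbf e_i)|$. The *excess* is
$$T_p(\pi)=T(\pi)-p(\Delta\pi),\qquad T_p(x,y)=T_{x,y}-p(y-x).$$
By subadditivity, $\mathbb ET_p(x,y)\ge0$. A path *gains* $g$ if its excess is at most $-g$.

The *$\sigma$-optimal* path between two points is the geodesic that minimizes $\sigma|\pi|$, with remaining ties broken by a fixed ordering of paths.

### 4.1. Standard inequalities

Besides the shape theorem and the Harris–FKG inequality, we use the following.

- **(K)** There is $c_0>0$ such that the probability that some self-avoiding $j$-step path from $0$ has $T<c_0j$ is at most $Ce^{-cj}$ [Kes86, Proposition 5.8].
- **(BK)** If $g_i(\pi)\ge0$ is a nonincreasing function of the weights on $\pi$, then $\mathbb E\sup\prod_ig_i(\pi_i)\le\prod_i\mathbb E\sup_\pi g_i(\pi)$. The supremum on the left is over edge-disjoint paths [BK85; Kes86, §4].
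- **(SI)** If two distinct, stochastically ordered laws satisfy (2.1)–(2.2), their shape functions differ by a factor of at least $1+c$ in every direction [BK93; GM, §2.1].

For an event $\mathcal B$, let $\Theta(\mathcal B)$ be the supremum, over self-avoiding paths from $0$, of the fraction of vertices at which the translate of $\mathcal B$ occurs.

**Lemma 4.1.** *If $\mathcal B$ depends only on weights within distance $r\ge1$ of $0$, then $\mathbb E\Theta(\mathcal B)\le Cr^d\,\mathbb P(\mathcal B)^{1/d}$.*

*Proof.* Split $\mathbb Z^d$ into $Cr^d$ classes, within each of which the translates are independent. There are at most $(C\theta^{-d})^k$ sequences $0=x_0,x_1,\dots,x_k$ with $\sum|x_i-x_{i-1}|\le k/\theta$. So one class contributes more than $\theta$ with probability at most $\sum_{k\ge1}(C\theta^{-d}\mathbb P(\mathcal B))^k$. Integrate over $\theta\in(0,1)$. $\square$

### 4.2. Regular paths

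A self-avoiding path is *$m$-regular* if the following holds for each subpath $\pi'$ and each self-avoiding path $\pi''$ with the same endpoints and at most $m$ steps:
$$T(\pi'')>T(\pi'),\qquad\text{or}\qquad T(\pi'')=T(\pi')\ \text{ and }\ \sigma(|\pi''|-|\pi'|)\ge-\sqrt m .$$
An *$m$-window* is a subpath with $m$ steps.

Let $\mathcal K_j$ be the event that some self-avoiding $j$-step path starting within distance $4j^3$ of $0$ has $T<c_0j$. A site is *$m$-sound* if no translate of $\mathcal K_j$ with $j\ge m^{1/3}$ occurs there. By (K) and Lemma 4.1,
$$\sum_j\Theta(\mathcal K_j)<\infty\quad\text{almost surely}.\tag{4.1}$$

**Lemma 4.2.** *Let $m$ be large. A subpath of a $\sigma$-optimal path that has at most $m$ steps and starts at an $m$-sound site $x$ is $m$-regular. The same holds for a geodesic of the weights $t(e)+b$ with $0<\sigma b\le c_0/2\wedge1$, unless two self-avoiding paths of at most $Cm$ steps, starting within distance $Cm$ of $x$, have passage times that differ by an amount in $(0,Cm|b|]$.*

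*Proof.* Let $\pi$ be the whole path, and let $\pi',\pi''$ be as in the definition. Let $y,y'$ be the first and last vertices of $\pi$ on $\pi''$. Replace $\pi[y,y']$ by the part of $\pi''$ between $y$ and $y'$. The result is self-avoiding. It arises by exchanging $\pi'$ for $\pi''$ and discarding four paths, each attached to an endpoint of $\pi'$.

If $\pi$ is $\sigma$-optimal, then $T(\pi'')-T(\pi')$ is at least the discarded time. If $T(\pi'')=T(\pi')$, the discarded paths have time zero, so by soundness each has fewer than $m^{1/3}$ steps. Optimality then gives $\sigma(|\pi''|-|\pi'|)\ge-4m^{1/3}$.

For shifted weights, optimality gives $T^{(b)}(\pi[y,y'])\le Cm$. By soundness, $\pi[y,y']$ has at most $Cm$ steps. In the absence of a near-tie, the replacement therefore cannot improve $(T,\sigma|\cdot|)$ lexicographically, and the same argument applies. $\square$

### 4.3. Polynomial fluctuations

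**Proposition 4.3.** *There is $\chi>0$ such that the following holds for large $n$ and $n\le|z|\le2n$. With probability at least $n^{-3}$, some geodesic from $0$ to $z$ has at most $Cn$ steps and an initial segment with $|T_p|\ge n^\chi$.*

*Proof.* By (2.3) we can write $t(e)=t^0(e)+w_0\kappa_e\xi_e$. Here $\kappa_e\in\{0,1\}$, $\mathbb P\{\kappa_e=1\}>0$, and $\xi_e$ is a fair bit independent of $(t^0(e),\kappa_e)$. Break ties between geodesics with independent uniform labels in $(0,1)$, so that costs are ordered lexicographically and are strictly positive. Let $\gamma$ be the optimal path.

With probability tending to one, $|\gamma|\le Cn$ by (K). Also with probability tending to one, $\gamma$ has at least $cn$ edges with $\kappa_e\xi_e=1$. To see this, raise all such weights by $1$ and apply (SI).

Condition on $\gamma$, the labels, $t^0$, $\kappa$, and the bits off $\gamma$. The path $\gamma$ is optimal exactly when each of its subpaths costs less than every detour that has the same endpoints and is edge-disjoint from $\gamma$. Hence the vector $(\kappa_e\xi_e)_{e\in\gamma}$ is uniform on a set $\mathcal P$ defined by upper bounds on sums over intervals. Pad it with zeros to length $N=4^K\asymp n$, and use the notation $\mathcal P_i,n_i$ of Lemma A.1.

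Fix $i$. Suppose that the bits up to $i$ and the bits after $i$ each extend to an element of $\mathcal P$. The left bits followed by zeros then satisfy all constraints. So every detour costs more than the increment of the prefix cost along $\gamma$ frozen at step $i$. It follows that $\gamma[0,i]$ is the optimal path between its endpoints, whatever the right bits are. The same holds for the right part. Thus $\gamma$ is determined by the environment and the vertex $\gamma_i$.

The expectation $\mathbb E[\,|\mathcal P_i|/n_i\,;\,i\le|\gamma|\le Cn]$ is the expected number of paths of this kind, so it is at most $Cn^d$. By the Markov and Jensen inequalities, the hypotheses of Lemma A.1 hold for the conditional law with probability at least $1/2$. Some initial segment then has an excess with conditional variance at least $n^{c}$. This excess is bounded by $Cn$ in absolute value, and the claim follows. $\square$

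## 5. Regular scales

### 5.1. The rise of a path

The *rise* $R(\pi)\ge0$ is the largest excess of a subpath of $\pi$. It is subadditive under concatenation and does not increase when loops are erased. Let $R(A,B)$ be the infimum of the rise over paths from $A$ to $B$.

**Lemma 5.1.** *In any subgraph of $\mathbb Z^d$, if $r\ge1$ and $\mathbb P\{R(A,B)\le r\}\ge q$, then $\mathbb P\{R(A,B)>Ckr\}\le(1-q)^k$ for all $k\in\mathbb N$.*

*Proof.* By approximation, assume the graph is finite. Let $U$ be the set of vertices reachable from $A$ with rise at most $u$. It is determined by the edges that touch it. On the event $U\cap B=\varnothing$, resample those edges. The new environment is independent of $U$, so with probability at least $q$ it contains a path from $A$ to $B$ of rise at most $r$. After its last visit to $U$, this path uses only one resampled edge. Hence $R(A,B)\le u+r+C$ in the original environment. Iterate. $\square$

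Define $D(z)=\mathbb ER(U,U+z)$, with $U$ uniform in the unit cube. This function is subadditive and satisfies $\mu(z)-p(z)-C\le D(z)\le C|z|$. In particular it is Lipschitz. The shape theorem, applied from both ends of a geodesic, gives $D(tv_0)=o(t)$.

Let $\Gamma_s$ be the connected component of $0$ in $\{D<s\}$. Then $\Gamma_s+\Gamma_t\subset\Gamma_{s+t}$.

**Lemma 5.2.** *Let $\Gamma\subset\mathbb R^d$ be a bounded, open, connected neighborhood of $0$. Choose $z_1,\dots,z_d\in\Gamma$ whose absolute determinant is at least half the supremum, and put $\Pi=\sum_i[-1,1]z_i$. Then $\Gamma\subset2\Pi$. Moreover, every point of $(3d+1)\sum_i z_i+\Pi$ is a sum of $C$ elements of $\Gamma$.*

*Proof.* The first claim follows from Cramer's rule. Join $0$ to $z_i$ by a curve $\gamma_i$ in $\Gamma$, and extend it by $\gamma_i(t+1)=\gamma_i(t)+z_i$. In the basis $(z_i)$, the map $t\mapsto\sum_i\gamma_i(t_i)$ is within $3d$ of the identity. By Brouwer's theorem, the image of $[0,6d+2]^d$ covers $[3d,3d+2]^d$. $\square$

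**Lemma 5.3.** *For large $s$, the set $\Gamma_s$ lies in a ball of radius $s^C$.*

*Proof.* Let $s=n^{\chi/2}$, and suppose that $\Gamma_s$ reaches distance $n^{2d+10}$. Then $\Gamma_s$ contains a point $z$ with $|z|\approx 3n/2$. By Lemma 5.1, $\mathbb P\{T_p(0,z)>n^\chi/2\}$ is stretched-exponentially small. Proposition 4.3 therefore gives fixed points $x,y$ such that, with probability at least $n^{-2d-5}$, a path from $x$ to $y$ of at most $Cn$ steps gains $n^\chi/2$.

Apply Lemma 5.2 to the component of $0$ in $\Gamma_s\cap\{|z|<n^{2d+10}\}$. We obtain $z_*$ and $\Pi$ with $D\le Cs$ on $z_*+\Pi$. The set $\Pi$ contains $n^{2d+6}$ lattice points at mutual distances at least $Cn$, which give independent trials.

Outside an event of stretched-exponentially small probability, two things happen. First, a path gaining $n^\chi/2$ joins one of these points $w$ to $w+y-x$. Second, by Lemma 5.1, all connections from $-z_*$ to these points $w$, and from $w+y-x$ to $z_*+y-x$, have excess at most $n^\chi/8$. Since the excess is deterministically at most $Cn^{2d+10}$, we get $\mathbb ET_p(-z_*,z_*+y-x)<0$. This is impossible. $\square$

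### 5.2. Uniform connections

Let $\Pi_s$ be the parallelotope that Lemma 5.2 assigns to $\Gamma_s$. Let $V(s)$ be the supremum of the determinants in that lemma. The function $k\mapsto\log V(2^k)$ is nondecreasing and $O(k)$. The Hardy–Littlewood maximal inequality gives $\kappa\ge d$ and infinitely many $s=2^k$ such that
$$|\log V(2^j)-\log V(2^k)|\le\kappa|j-k|\qquad\text{for all }j\ge0 .$$
Call these scales *regular*.

From now on, $s$ is a large regular scale and constants do not depend on it. Put $\Pi=\Pi_s$ and $\ell=\max_\Pi p$, and let $\|\cdot\|$ be the norm with unit ball $\Pi$. The bounds on $D$ give
$$\ell/s\to\infty,\qquad \ell\le s^C,\qquad \{|z|\le cs\}\subset\Pi\subset\{|z|\le C\ell\}.$$
Comparing volumes of nested convex bodies, and using $j\Gamma_t\subset\Gamma_{jt}$, we get
$$c(t/s)^\kappa\,\Pi\subset\Pi_t\subset C(t/s)\Pi\quad(t\le s),\qquad\Gamma_t\subset C(t/s)^\kappa\,\Pi\quad(t\ge s).\tag{5.1}$$

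**Lemma 5.4.** *Let $\psi(\rho)=C\max(\rho,\rho^{1/\kappa})$ with $C$ large. For fixed $\rho>0$ and large $s$, there is a lattice vector $\zeta_\rho\in\Gamma_{\psi(\rho)s}$ with $\|\zeta_\rho\|\le\psi(\rho)$ and*
$$\mathbb E\max_{x,y\in\rho\Pi}R(x,y+\zeta_\rho)\le\psi(\rho)s .$$

*Proof.* Put $\rho_j=2^{-j}\rho$ and $\psi_j=C'\max(\rho_j,\rho_j^{1/\kappa})$. By Lemma 5.2 and (5.1), there are vectors $c_j$ with $\|c_j\|\le\psi_j$ and $c_j+\rho_j\Pi\subset\Gamma_{\psi_js}$.

Expand $y\in\rho\Pi$ as $\sum_{j\ge0}y_j$, where $y_j$ has coordinates $\pm\rho_j/2$ in the basis defining $\Pi$. The points $\sum_{i\le j}y_i-\sum_{i>j}c_i$ form a chain from $-\sum_ic_i$ to $y$, with increments $y_j+c_j$. At level $j$ there are $2^{d(j+1)}$ possible links. By Lemma 5.1, their largest rise has mean at most $C(j+1)(\psi_js+1)$. After $C\log s$ levels the chain is within bounded distance of $y$.

Summing over levels bounds $\mathbb E\max_yR(-\sum c_i,y)$ by $C\psi_0s+C\log^2s$. The symmetry $x\mapsto-x$, combined with path reversal, gives the same bound for $\mathbb E\max_xR(x,\sum c_i)$. Let $\zeta_\rho$ be $2\sum c_i$, rounded. $\square$

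Since $R(x,y)\ge-p(y-x)$, the lemma also gives $p(\zeta_\rho)\ge\rho\ell$ for large $s$.

To discretize paths in a ball $M\Pi$, cover the ball by translates of $(r/2)\Pi$. The *$r$-class* of a path is a pair of these translates containing its endpoints. The number of classes is bounded in terms of $M$ and $r$.

## 6. A fast straight geodesic

**Lemma 6.1.** *There is $\lambda_0$ such that for every $\lambda\ge\lambda_0$ and $C_1$ there is $\rho>0$ with the following property. Let $\Omega$ be a symmetric convex body containing the unit ball, $q\le\mu$ a linear functional, and $w\ge1$. A* piece *is a self-avoiding path that starts in $\Omega$ and stops when its displacement first leaves $\Omega$. Suppose that, with probability at least $1-\rho$,*

- *every piece has $T_q\ge w$, and*
- *every self-avoiding path in $3\Omega$ has $T_q\ge-C_1w$.*

*Then, with the supremum over self-avoiding paths that start in $\Omega$,*
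$$\mathbb E\exp\Big(\lambda\sup_\pi\big[\tfrac14\|\Delta\pi\|_\Omega-T_q(\pi)/w\big]\Big)\le C(\lambda,C_1).$$

*Proof.* Let $G$ be the largest value of $-T_q$ on a self-avoiding path in $3\Omega$. A large gain splits into disjoint smaller gains, so (BK) gives $\mathbb P\{G\ge k(C_1w+C)\}\le\rho^k$. Let $W$ be the least value of $T_q$ on a piece. For small $\rho$, the Cauchy–Schwarz inequality gives $\mathbb Ee^{-\lambda W/w}\le2e^{-\lambda}$.

Cut $\pi$ into $n$ translated pieces and a remainder, so that $\|\Delta\pi\|_\Omega\le2(n+1)$. Locate their starting points on a lattice $\Omega$-net. There are at most $C_d$ choices for each successive net point. By (BK), the expectation is at most $C(\lambda,C_1)\sum_n(2C_de^{-\lambda/2})^n$. $\square$

### 6.1. Existence of gains

**Lemma 6.2.** *There are $g_1,\rho_1>0$ and infinitely many regular scales at which some $z_1\in\mathbb Z^d$ with $\|z_1\|\le C$ satisfies $\mathbb P\{T_p(0,z_1)\le-g_1s\}\ge\rho_1$.*

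*Proof.* Let $G$ be the largest gain of a path in $30\Pi$. Suppose first that $G/s\to0$ in probability along the regular scales. We verify the hypotheses of Lemma 6.1 with $\Omega=10\Pi$, $q=p$, $\lambda=\lambda_0$, $C_1=1$ and $w=\varepsilon s$.

Fix $r$ with $\psi(r)\le1/10$. If $G\le\varepsilon s$, a piece of excess at most $\varepsilon s$ has rise at most $3\varepsilon s$. The curve $2\zeta_r+\pi_i-\pi_0$ starts in $\Gamma_s$ and leaves it. So the piece has an initial segment, from $x$ to $y$, with $D(2\zeta_r+y-x)\ge s-C$.

Suppose such segments exist with probability at least $\rho/2$. Then one $r$-class contains such a segment with probability at least $c\rho$. Lemmas 5.1 and 5.4 give
$$s-C\le2\psi(r)s+C\varepsilon s/\rho,$$
which is false for small $\varepsilon$ and large $s$. So Lemma 6.1 applies. It implies that $T_p(0,nv_0)$ grows linearly in $n$, contrary to the shape theorem.

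Hence there is $\varepsilon>0$ for which $\mathbb P\{G\ge\varepsilon s\}$ is bounded below along infinitely many regular scales. Take $r$ with $\psi(r)\le\varepsilon/8$, and fix an $r$-class in which such a gain has probability bounded below. By Lemma 5.4, each end of this class can be connected to a fixed point, with excess at most $2\psi(r)s$, with probability at least $1/2$. All three events are decreasing, so the Harris inequality completes the proof. $\square$

### 6.2. Confinement

**Lemma 6.3.** *There is $c>0$ such that, for every $\lambda\ge\lambda_0$ and all large $s$,*
$$\mathbb E\exp\Big(\lambda\sup_\pi\big[c\|\Delta\pi\|-T_p(\pi)/s\big]\Big)\le C(\lambda).\tag{6.1}$$
*The supremum is over self-avoiding paths of at most $\ell$ steps that start in $\Pi$.*

*Proof.* Let $\Omega=M\Pi\cap\{|p|\le\varepsilon\ell\}$, $\zeta=\zeta_3$, $C_0=4\psi(3)+1$ and $K_0=4C_0+3$. We claim that, for a large fixed $M$, the following events have arbitrarily small probability when $\varepsilon$ is small and $s$ is large:

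(a) some path in $3\Omega$ gains $C_0s$;

(b) some path in $3\Omega$ has $\|\Delta\pi\|\ge M$ and rise at most $K_0s$.

There are $c/\varepsilon$ disjoint lattice translates of $3\Omega$ by vectors in $\Pi$. Suppose a certain kind of path occurs in $3\Omega$ with probability at least $\rho$. Choose a $2$-class in which it occurs with probability at least $c_M\rho$, and let $x,y$ be the endpoints of one such path. With probability at least $1-\eta$, where $\eta\to0$ as $\varepsilon\to0$, such a path joins $x+3\Pi$ to $y+3\Pi$. Lemma 5.4 extends it to a path from $x-\zeta$ to $y+\zeta$.

For (a), take a minimal subpath that gains $C_0s$. Its rise is at most $C_0s+C$. Lemma 5.1 then bounds the $L^2$ norm of $R(x-\zeta,y+\zeta)$ by $CC_0s$. Therefore
$$0\le\mathbb ET_p(x-\zeta,y+\zeta)\le-(1-\eta)C_0s+2\psi(3)s+CC_0s\sqrt\eta,$$
which is false for small $\eta$.

For (b), let $t=C'K_0s$ with $C'$ large. By (5.1), we can choose $M$ so that the curve $2\zeta+\pi_i-\pi_0$ starts in $\Gamma_t$ and leaves it. Pass to an initial segment with $D(2\zeta+\Delta\pi)\ge t-C$. The extension and Lemma 5.1 give $D(2\zeta+y-x)\le CK_0s$, a contradiction. This proves the claim.

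Now put $H=(C_0+1)/\varepsilon$ and $q=(1-Hs/\ell)p$, so that $T_q=T_p+Hs\,p(\Delta\pi)/\ell$. Off the events (a) and (b), every piece has $T_q\ge s$:

- If $p(\Delta\pi)>\varepsilon\ell$, then $T_q\ge-C_0s+(C_0+1)s$.
- If $p(\Delta\pi)<-\varepsilon\ell$, then $T_q\ge\varepsilon\ell/2$.
- If $\|\Delta\pi\|>M$, then $T_q\ge K_0s-2C_0s-2(C_0+1)s$.

Moreover, every path in $3\Omega$ has $T_q\ge-(7C_0+6)s$. Given $\lambda$, choose $\varepsilon$ so that Lemma 6.1 applies with $w=s$. Finally, $C/\varepsilon$ translates of $\Omega$ cover $\Pi$, and $T_q\le T_p+CHs$ on paths of at most $\ell$ steps. This gives (6.1) with $c=1/(4M)$. $\square$

### 6.3. A linear stretch

**Proposition 6.4.** *There are $c_*,C_*>0$ such that every $\delta>0$ admits an integer $K\ge1/\delta$ and a number $c_\delta>0$ with the following property. For infinitely many regular scales there are lattice points $x_0,x_1,z$ and a number $g$ with*
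$$\|z\|\le C_*K,\qquad p(z)\ge c_*K\ell,\qquad c_*Ks\le g\le C_*Ks,$$
*for which the statement below holds. Let $k=K\lfloor\ell\rfloor$, $|\theta|\le C_p$ and $Z=\{\theta<p\le\theta+p(z)\}$. With probability at least $c_\delta$, the $\sigma$-optimal path $\hat\gamma$ from $x_0$ to $x_1$ has a subpath $\gamma\subset Z$ such that:*

1. *$\gamma$ joins the two sides of $Z$, starts in $\delta K\Pi$ and ends in $z+\delta K\Pi$;*
2. *for all $i\le j$,*
$$\|\gamma_j-\gamma_i-(j-i)z/k\|\le\delta K\qquad\text{and}\qquad|T_p(\gamma[i,j])+(j-i)g/k|\le\delta Ks;$$
3. *at most $\delta Ks$ other edges of $\hat\gamma$ lie in $Z$.*

*Proof.* Work at the scales of Lemma 6.2, with $N$ large and fixed. By the Harris inequality, the event $E=\{T_p(0,Nz_1)\le-g_1Ns\}$ has probability at least $\rho_1^N$. Cut the $\sigma$-optimal path from $0$ to $Nz_1$ into portions of $\lfloor\ell\rfloor$ steps. By (K), there are at most $CN$ portions, except with probability $o(1)$ as $s\to\infty$.

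Let $d_j$ be the largest $\|\cdot\|$-distance of portion $j$ from its starting point. Let $G_j$ be the largest gain within that portion. We claim that, for some $H$ independent of $N$, with conditional probability at least $1/2$ given $E$,
$$\sum_jd_j\le CN,\qquad\sum_j(G_j/s-H)^+\le g_1N/2 .\tag{6.2}$$

For the first bound, cut each portion at its farthest point, and locate the starting points of the resulting subpaths on a $\Pi$-net. Sum over sequences of net points, using (BK) and (6.1) with $\lambda=\lambda_0$. This bounds the corresponding exponential moment of $\sum[\frac c2\|\Delta\|-T_p/s]$ by $e^{CN}$. The total excess is negative on $E$, so Markov's inequality gives the bound.

Given the first bound, the subpaths realizing the $G_j$ start near one of at most $e^{C'N}$ sequences of net points. For any $\lambda$, (6.1) lets us choose $H$ so that the largest gain $G$ starting near one net point satisfies $\mathbb Ee^{\lambda(G/s-H)^+}\le2$. Taking $\lambda$ large and applying (BK) gives the second bound.

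Let $o_j$ be $d_j$ plus the oscillation of $T_p/s$ within portion $j$. Since the total excess is negative, (6.2) gives $\sum o_j\le CN$. We claim that, for large $N$, these bounds force a block of $3K\ge3/\delta$ consecutive portions on which position and $T_p/s$ are within $\delta K$ of linear functions. The slopes per portion are bounded by a constant, and the slope of $T_p/s$ is at most $-c$. These constants do not depend on $\delta$.

Suppose not, and take counterexamples with $N\to\infty$. Divide the portion index, the position, the excess $T_p/s$ and the partial sums of the $o_j$ by $N$. Helly's theorem gives limits of bounded variation on an interval $[0,C]$. The limiting excess $\phi$ has total increment at most $-g_1$, and $\phi(t)+Ht$ has negative variation at most $g_1/2$. Hence
$$\int_0^C\max(\phi',-H)\,dt\le-g_1/2 .$$
So $\phi'\le-c$ on a set of measure at least $c$. At some point of this set, all the limit functions are differentiable with derivatives bounded by a constant. A short interval around that point supplies the block, because the $o_j$ control the path between grid points. This is a contradiction.

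By pigeonholing, and at the cost of a constant factor in $\delta$, we may take $K$, the location of the block and the slopes to be deterministic. Translate so that the middle third of the block runs approximately from $0$ to $z$, with gain approximately $g$. Since $p(\Delta)=T-T_p$, (K) gives $p(z)\ge c_*K\ell$.

Every subpath of $\hat\gamma$ has excess at most $CNs=o(\ell)$. So $\hat\gamma$ backtracks in $p$ by $o(\ell)$, and only the block enters $Z$. Let $\gamma$ be its last entry into $Z$ from below, followed up to the next exit. Any other edge in $Z$ lies in one of two subpaths of the block with $p$-displacement at most $C$. By linearity, these have passage time at most $C\delta Ks$. By (K), they have at most $C\delta Ks$ steps, except with probability $o(1)$. Rescaling $\delta$ completes the proof. $\square$

## 7. The insertion argument

Fix parameters $m'\le\ell\le m$, a vector $v$ and $\varepsilon>0$. An index $0\le i<|\pi|$ of a path is *flagged* if $i+m>|\pi|$ or one of the following holds:

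- **(F1)** $p(\pi_{i+m'}-\pi_i)\le c_0m'/2$;
- **(F2)** the window $\pi[i,i+m]$ is not $m$-regular;
- **(F3)** this window has a subpath of at least $\ell$ steps whose mean step is within $\varepsilon$ of $v$ or $-v$.

Let $F(\pi)$ be the number of flagged indices, and define
$$\mathcal C(\pi)=T_p(\pi)+\eta F(\pi),\qquad A(x)=\mathbb E\min_{\pi:0\to x}\mathcal C(\pi).$$
Here paths need not be self-avoiding. The cost $\mathcal C$ is subadditive under concatenation. Summing the increments in (F1) gives $|\pi|\le C(|\Delta\pi|+F(\pi))$. Hence minimizers exist, and their lengths are deterministically bounded.

**Proposition 7.1.** *For every small $\varepsilon>0$ there are $c_1,C_1>0$ and a sequence of parameters $(m',\ell,m,v)$ with $m'\to\infty$, $m\le C_1\ell$, $|v|\le C$ and $p(v)>0$, such that for each of them and all sufficiently small $\eta>0$,*
$$A(x)\ge c_1\eta|x|\qquad\text{for all }x\in\mathbb Z^d .$$

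*Proof.* Fix a large integer $J$, and then $\delta$ with $J\delta$ much smaller than $\varepsilon$ and $1/J$. Take $K,k,z,g$ from Proposition 6.4, and set
$$v=z/k,\qquad m=C_2k,\qquad m'=\lfloor\sqrt s\rfloor,\qquad\rho=3C_*K/J,\qquad\zeta=\zeta_{\rho},$$
where $C_2$ is a large constant. We take $s$ large, then $\eta$ small, and then $n$ below large. Constants $c_\delta,C_\delta$ do not depend on $s,\eta,n$.

**Step 1. Costs computed from one region.** For a slab or half-space $Z$, let $\mathcal C_Z(\pi)$ be the supremum of $\mathcal C(\pi)$ over all choices of the weights outside $Z$. Let $\hat T_Z(\pi)$ be $\eta|\pi|$ plus the excess computed with weight $M_0$ outside $Z$. Then $\mathcal C\le\mathcal C_Z\le\hat T_Z$, and $\hat T_Z$ is nondecreasing in the weights. We write $\mathcal C_Z(x,y)$ and $\hat T_Z(x,y)$ for the minima over paths. Put $\partial a=\{y:|p(y)-a|\le C_p\}$.

Consider a self-avoiding path of rise $r$ whose endpoints lie in a slab $Z$ or its boundary layers. Its edges outside $Z$ lie in an initial and a final segment, each of passage time at most $r+C$. By (K), these segments have $C(r+\log^2s)$ steps, up to an error of negligible mean. So Lemma 5.4 gives, for any translate $B$ of $\rho\Pi$,
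$$\mathbb E\max\hat T_Z(x,y+\zeta)\le C\rho s\le g/100 .\tag{7.1}$$
The maximum is over $x,y\in B$ with $x$ and $y+\zeta$ in $Z$ or its boundary layers. The second inequality holds by our choice of $J$.

**Step 2. The host path.** Suppose $A(x_0)<c_1\eta|x_0|$ for some $x_0$. Since $A\ge\mu-p$, we have $p(x_0)\ge c|x_0|$. Let $a_0$ be uniform on the middle third of $[0,np(x_0)]$, independently of the weights. Define
$$\mathcal V(x)=\mathbb E\min_{y\in\partial a_0}\big[\mathcal C_{\{p\le a_0\}}(0,y)+\mathcal C_{\{p>a_0\}}(y,x)\big]\ \ge A(x)\ge0 .$$
Concatenate $n$ minimizers of displacement $x_0$, and replace the boundedly many that come near level $a_0$. This gives $\mathcal V(nx_0)\le nA(x_0)+O(1)$. Let $x$ minimize $\mathcal V(x)+\sqrt\eta\,|x-nx_0|$. Then
$$\mathcal V(x)\le c_1\eta n|x_0|,\qquad|x-nx_0|\le c_1\sqrt\eta\,n|x_0|,\qquad\mathcal V(x+z+3\zeta)\ge\mathcal V(x)-1 .\tag{7.2}$$

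Put $x^*=x+z+2\zeta$. The *host* $\pi$ is a minimizer of $\mathcal C$ from $0$ to $x^*$. Since $\mathbb ET_p(\pi)\ge0$, we have $\mathbb EF(\pi)\le2c_1n|x_0|$.

Call an index *calm* if, in every interval of indices containing it, at most a small fixed fraction is flagged. By the maximal inequality, at most $CF(\pi)$ indices are not calm. If $i$ is calm, summing the increments in (F1) gives
$$p(\pi_{j'}-\pi_j)\ge c_0(j'-j)/4-Cm'\qquad\text{whenever }j\le i\le j' .\tag{7.3}$$

Set $a_1=a_0+p(\zeta)$, $a_2=a_1+p(z)$ and $a_3=a_2+p(\zeta)$. Say that the host is calm if its first passage above each of these four levels occurs at a calm index. Because $a_0$ is uniform,
$$\mathbb P\{\text{the host is not calm}\}\le Cc_1 .\tag{7.4}$$
We will show that this probability is at least $c_\delta$. That is a contradiction for small $c_1$.

**Step 3. Five regions.** The four levels cut space into regions $Z_0,Z_1,Z,Z_3,Z_4$, in increasing order of $p$. Each region includes its upper level. Define
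$$f_0(y)=\mathcal C_{Z_0}(0,y),\qquad f(y)=\min_{y'\in\partial a_0}\big[f_0(y')+\hat T_{Z_1}(y',y)\big],$$
$$h_0(y)=\mathcal C_{Z_4}(y,x^*),\qquad h(y)=\min_{y'\in\partial a_3}\big[\hat T_{Z_3}(y,y')+h_0(y')\big].$$
Let $Y\in\partial a_0$ minimize $f_0(y)+h_0(y+z+2\zeta)$, with minimum value $V_0$. By independence and translation invariance, $\mathbb EV_0=\mathcal V(x)$. For $0\le j\le J$, let
$$B_j=Y+\zeta+(j/J)z+\rho\Pi,$$
and put
$$W=V_0+\max_{y\in B_0\cap\partial a_1}\hat T_{Z_1}(Y,y)+\max_{y'\in B_J\cap\partial a_2}\hat T_{Z_3}(y',Y+z+2\zeta).$$
By the definitions and (7.1),
$$f(y)+h(y')\le W\quad(y\in B_0\cap\partial a_1,\ y'\in B_J\cap\partial a_2),\qquad\mathbb EW\le\mathcal V(x)+g/50 .\tag{7.5}$$
These objects are measurable with respect to the $\sigma$-algebra $\mathcal G$ generated by $a_0$ and the weights in $Z_0,Z_1,Z_3,Z_4$.

**Step 4. A typical slab need not give a large gain.** With $y\in\partial a_1$, $y'\in\partial a_2$ and $w,w'\in B_j\cap Z$, define
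$$\Psi_*=\min\big[f(y)+\hat T_Z(y,y')+h(y')\big],\qquad\Psi_j=\min\big[f(y)+\hat T_Z(y,w)+\hat T_Z(w',y')+h(y')\big].$$
Thus $\Psi_j$ allows one free jump inside $B_j$.

In an independent environment on $Z^+=\{a_1<p\le a_3\}$, let
$$\Phi=\min\big[f(y)+\hat T_{Z^+}(y,y'+\zeta)+h(y')\big],\qquad\bar\Phi=\mathbb E[\Phi\mid\mathcal G].$$
Translate $Z_3$ and $Z_4$ by $\zeta$. Every path counted in $\Phi$ is then a competitor in the definition of $\mathcal V(x^*+\zeta)$. By (7.2), $\mathbb E\bar\Phi\ge\mathcal V(x)-1$.

For each $\Psi\in\{\Psi_*,\Psi_0,\dots,\Psi_J\}$ we claim that
$$\mathbb E[\Psi\mid\mathcal G]\ge\bar\Phi-g/100,\qquad\mathbb E\big[((\Psi-W)^+)^2\mid\mathcal G\big]\le C_\delta s^2 .\tag{7.6}$$

The variable $\Psi_j$ is the sum of a left minimum and a right minimum. In the environment on $Z^+$, compute the left one from $Z$ and the right one from $Z+\zeta$. This does not change the conditional mean of their sum. Joining the two minimizers by (7.1) gives a competitor for $\Phi$. For $\Psi_*$, instead extend the minimizer from $y'$ to $y'+\zeta$ through $Z^+\setminus Z$, which is independent of that minimizer. This proves the first bound.

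By Proposition 6.4, with probability at least $c_\delta$ there is a path in $Z$ of rise at most $\delta Ks$ that goes from $B_0\cap\partial a_1$ through every $B_j$ to $B_J\cap\partial a_2$. Lemma 5.1 in the subgraph $Z$, together with (7.5), gives the second bound. The term $\eta|\cdot|$ is negligible by (K).

Consequently $\bar\Phi-W$ is at most $C_\delta s$ and has mean at least $-g/40$. So the event $\mathcal E=\{\bar\Phi-W\ge-g/4\}\in\mathcal G$ has probability at least $c_\delta$. On $\mathcal E$, (7.6) and the Cauchy–Schwarz inequality give $\mathbb P\{\Psi\ge W-g/2\mid\mathcal G\}\ge c_\delta$. Each $\Psi$ is increasing in the weights of $Z$. By the Harris inequality,
$$\mathbb P\{\text{every }\Psi\text{ is at least }W-g/2\mid\mathcal G\}\ge c_\delta\qquad\text{on }\mathcal E .\tag{7.7}$$

**Step 5. Planting the fast geodesic.** Realize the weights of $Z$ as the restriction of an independent i.i.d. environment $\omega'$, translated by $Y+\zeta$. This leaves the overall law unchanged. With conditional probability at least $c_\delta$, the paths $\hat\gamma$ and $\gamma$ of Proposition 6.4 exist in $\omega'$.

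Given $\hat\gamma$ and its weights, the optimality of $\hat\gamma$ is an increasing event in the other weights. These other weights therefore dominate the product law. Let $\Psi'$ denote $\Psi$ computed with weight $M_0$ on the edges of $\hat\gamma$. By (7.7), with probability at least $c_\delta$, the path $\gamma$ exists and
$$\text{every }\Psi'\text{ is at least }W-g/2 .\tag{7.8}$$
By (K) and Lemma 4.2, we may also assume that $\gamma$ is $m$-regular in $\omega'$. This fails only with probability $o(1)$ as $s\to\infty$.

**Step 6. The host meets $\gamma$ at two distant points.** Work on the event of Step 5, and suppose that the host is calm. Let $\pi^*$ be its last entry into $Z$ from below, followed up to the next exit. Write $y,y'$ for the endpoints of $\pi^*$.

By (7.3), the host passes from level $a_0$ to level $a_3$ in at most $m/3$ steps, if $C_2$ is large. By calmness, this passage lies in the window of an unflagged index. In particular, $\pi^*$ is self-avoiding and $m$-regular.

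Split the host at $y$, at $y'$, and at its first passages above $a_0$ and $a_3$. By (7.3), each part has at most $Cm'$ steps outside its own region. At most $Cm$ indices lie near the four levels. Hence
$$f(y)+T_p(\pi^*)+h(y')\le\mathcal C(\pi)+Cm'+C\eta m\le W-0.9g .\tag{7.9}$$
The second inequality compares the host with the route through $\gamma$, using (7.5).

If $\pi^*$ misses $\gamma$, then by Proposition 6.4(3) the left side of (7.9) is at least $\Psi_*'-C\delta Ks$. This contradicts (7.8).

So let $w,w'$ be the first and last vertices of $\pi^*$ on $\gamma$. Suppose their indices on $\gamma$ differ by at most $k/J$. Then they lie in a common $B_j$. Since $\gamma$ is a geodesic in $\omega'$, Proposition 6.4(2) gives $T_p(\pi^*[w,w'])\ge-g/J-\delta Ks$, in either order of $w$ and $w'$. The left side of (7.9) is then at least $\Psi_j'-g/J-C\delta Ks$, which again contradicts (7.8).

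Thus the part of $\gamma$ between $w$ and $w'$ has more than $k/J\ge2\ell$ steps. It and $\pi^*[w,w']$ both lie in $Z$, where the two environments agree, and both are $m$-regular. So they have equal passage times, and their lengths differ by at most $\sqrt m$. By Proposition 6.4(2), the mean step of $\pi^*[w,w']$ is within $CJ\delta+o(1)\le\varepsilon$ of $v$ or $-v$. This is (F3), yet the index is unflagged.

Hence the host is not calm on the event of Step 5, contradicting (7.4). $\square$

**Corollary 7.2.** *Fix parameters from Proposition 7.1 and a small $\eta\ge0$. For large $n$, with probability at least $1-e^{-\sqrt n}$, every self-avoiding $n$-step path from $0$ satisfies $\mathcal C(\pi)\ge c_1\eta|\Delta\pi|-n^{0.9}$.*

*Proof.* The minimum cost over such paths ending at $x$ has mean at least $c_1\eta|x|$. The cost of each path depends on at most $C_mn$ weights, and each weight changes it by at most $C_m$. By Talagrand's convex distance inequality [Tal], the minimum deviates from its mean by $n^{0.9}$ with probability at most $Ce^{-c_mn^{0.8}}$. Sum over $x$. $\square$

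## 8. Proofs of the main theorems

### 8.1. Uniqueness of the mean step

**Theorem 8.1.** *Given $p$ and $\sigma$, there is a deterministic vector $u$ with $p(u)>0$ such that the following holds almost surely. Let $\pi^n$ be any self-avoiding paths from $0$ such that*

- *$|\pi^n|\to\infty$ and $T_p(\pi^n)=o(|\pi^n|)$, and*
- *the fraction of $m$-windows of $\pi^n$ that are not $m$-regular tends to $0$ as $n\to\infty$ and then $m\to\infty$.*

*Then $\Delta\pi^n/|\pi^n|\to u$.*

*Proof.* Fix $\varepsilon$. Pass to a subsequence of the parameters in Proposition 7.1, indexed by $l$, along which $v\to v_\varepsilon$. For each $l$, use $\eta=0$ and one admissible $\eta>0$. By Lemma 4.1, the failure events in Corollary 7.2 have $\Theta\to0$ almost surely as the path length grows. Work on this event and on (4.1).

View $\pi^n$ from a uniformly chosen index. At each later index, record the step, its weight, and the regularity indicators for all $m$. Every subsequential weak limit is a stationary process. Let $U$, $\bar t$ and $q_l$ be its ergodic averages of the steps, the weights and the flags with parameters $l$. By (4.1) and Corollary 7.2, almost surely
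$$\bar t\ge c_0,\qquad\bar t\ge p(U),\qquad\bar t-p(U)+\eta q_l\ge c_1\eta|U| .$$
The variable $\bar t-p(U)$ has mean zero, because $T_p(\pi^n)=o(|\pi^n|)$. So $p(U)=\bar t\ge c_0$, and $q_l\ge c\,c_1$ for every $l$.

As $l\to\infty$, the probability of (F1) tends to zero by the ergodic theorem, and that of (F2) tends to zero by hypothesis. Consider the invariant event that $U$ is at distance more than $\varepsilon$ from both $v_\varepsilon$ and $-v_\varepsilon$. On this event the probability of (F3) also tends to zero, by the ergodic theorem and $m\le C_1\ell$. The event is therefore null.

Since $p(U)\ge c_0$ and $p(v_\varepsilon)\ge0$, we conclude that $|U-v_\varepsilon|\le\varepsilon$ for small $\varepsilon$. Every limit point of $\Delta\pi^n/|\pi^n|$ is the mean of such a $U$, so it lies within $\varepsilon$ of the deterministic vector $v_\varepsilon$. Let $\varepsilon\to0$ along a sequence. $\square$

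### 8.2. Geodesic length and strict convexity

*Proof of Theorems 2.1 and 2.4.* Choose $p\le\mu$ with $p(\xi)=\mu(\xi)$, and let $x_n/n\to\xi$. The $\sigma$-optimal paths from $0$ to $x_n$ satisfy the hypotheses of Theorem 8.1, by the shape theorem, Lemma 4.2 and (4.1). Hence $\xi$ is a positive multiple of $u$, and the lengths of these paths, divided by $n$, converge to $|\xi|/|u|$.

The vector $u$ does not depend on $\xi$. So each supporting hyperplane touches the limit shape at only one point. This proves Theorem 2.4.

To identify the limit, take $b_j\to0$ with sign $\sigma$. Let $\pi^j$ be a geodesic for the weights $t(e)+b_j$ from $0$ to $x_{n_j}$, with $n_j$ growing fast enough. By (2.4) and concavity, $|\pi^j|/n_j$ converges to $\mu_\xi'(0+)$ if $\sigma=+1$, and to $\mu'_\xi(0-)$ if $\sigma=-1$. Continuity of $\mu_\xi$ gives $T_p(\pi^j)=o(n_j)$.

For fixed $m$, the near-tie event in Lemma 4.2 is local and decreases to the empty set as $b\to0$. By Lemma 4.1, its $\Theta$ tends to zero almost surely. So the paths $\pi^j$ also satisfy the hypotheses of Theorem 8.1, and $|\pi^j|/n_j\to|\xi|/|u|$. This proves Theorem 2.1. $\square$

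### 8.3. The singular shifts

*Proof of Theorem 2.2 and Corollary 2.3.* The weights $t(e)+b$ satisfy (2.1)–(2.3). Almost surely, if two self-avoiding paths have equal passage times, then every weight on their symmetric difference is an atom. Their equality is then an integer relation among the shifted atoms, whose coefficient sum is the difference of the two lengths. So if $b$ is not resonant, $\underline L^{(b)}_{0,x}=\overline L^{(b)}_{0,x}$ for all $x$. Theorem 2.1 gives differentiability at $b$.

Suppose $b$ is resonant. If zero is a shifted atom, nondifferentiability is [KRS, Theorem 2.6]. Otherwise, doubling the relation gives $k,l\ge1$ such that a sum of $k+2l$ shifted atoms equals a sum of $k$ shifted atoms. For bounded laws that satisfy (2.2) and such a relation, Jacquet [Jac] proved that $\overline L_{0,x}-\underline L_{0,x}\ge c|x|$ with probability tending to one. Then (2.4) gives $\mu_\xi'(b-)>\mu_\xi'(b+)$.

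For atoms $0$ and $1$, resonance means $b=-n_1/(n_0+n_1)$, that is, $b\in\mathbb Q$. A single atom $a$ is resonant only at $b=-a\le-r_0$. Finally, a differentiable concave function is continuously differentiable. $\square$

## Appendix A. Height functions with one-sided constraints

Let $N=4^K$, and let $\mathcal P\subset\{0,1\}^N$ be a nonempty set defined by upper bounds on sums over intervals. Let $\xi$ have the uniform law $\nu$ on $\mathcal P$, and put $S_a=\xi_1+\dots+\xi_a$. Let $\mathcal P_i$ be the projection of $\mathcal P$ on the coordinates after $i$. Let $n_i$ be the number of elements of $\mathcal P$ that agree with $\xi$ up to $i$.

**Lemma A.1.** *For all $A,\alpha>0$ there is $\varepsilon>0$ such that the following holds for large $K$. If $\mathbb ES_N\ge\alpha N$ and $\mathbb E\log(|\mathcal P_i|/n_i)\le AK$ for all $i$, then $\max_a\operatorname{Var}S_a\ge N^{2\varepsilon}$.*

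*Proof.* Suppose not. Below, $c$ and $C$ depend only on $A$ and $\alpha$. We choose $\beta$ small, then $\varepsilon'$ small and $u_0$ large, and finally $\varepsilon$ small.

**Step 1. Structure of $\nu$.** The constraints are integer bounds on the differences $S_b-S_a$. So for each $i$, the vectors $(S_a-S_i)_a$ form a sublattice of $\mathbb Z^{N+1}$, and $\nu$ satisfies the FKG inequality in these coordinates.

The set of admissible $S$ is also closed under coordinatewise midpoints, rounded either down or up. The discrete Prékopa–Leindler inequality [KL, HKS] states that finite sets $U,V\subset\mathbb Z^N$ satisfy
$$|U|\,|V|\le\big|\lfloor (U+V)/2\rfloor\big|\,\big|\lceil (U+V)/2\rceil\big| .$$
Iterating it gives, for convex $U,V\subset\mathbb R^N$ and $\beta=2^{-r}$,
$$\nu\big((1-\beta)U+\beta V+[-1,1]^N\big)\ge\nu(U)^{1-\beta}\nu(V)^\beta .\tag{A.1}$$

Let $Y$ be a centered affine function of $S$ that is $2$-Lipschitz in the supremum norm. Put $q=100\|Y\|_1+1$. By (A.1) with $\beta=1/2$, the tail $G(t)=\nu(Y\ge t)$ satisfies $G(2t+q+4)\le G(t)^2/0.99$. The same holds for $-Y$. So $Y$ has exponential tails at scale $q$. If $\|Y\|_2\ge u_0/2$, the Paley–Zygmund inequality now gives
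$$\nu(Y\ge c\|Y\|_2)\ge c\qquad\text{and}\qquad\nu(Y\le0)\ge c .\tag{A.2}$$

**Step 2. Statistics with little noise.** Regard $x_a=S_a-\mathbb ES_a$ as a point of $L^2(\nu)$, with norm $\|\cdot\|_2$. Let $I$ be a $4$-adic interval with quarters $I_1,\dots,I_4$. For $u=2^lu_0\le8N^\varepsilon$, define
$$\phi_I(u)=\max_y\frac1{|I|}\sum_{a\in I}e^{-\|x_a-y\|_2^2/u^2}.$$
Then $\phi_I\le\frac14\sum_j\phi_{I_j}$. The nonnegative gaps
$$\sum_u\Big[\tfrac14\sum_j\phi_{I_j}(u)^2-\phi_I(u)^2\Big]$$
telescope along the intervals that contain a uniform position $i$. Their expected total is at most $C\varepsilon K$. Call $I$ *good* if its gap is at most $\gamma$, a small number to be chosen in terms of $\varepsilon'$. For small $\varepsilon$, the expected number of intervals containing $i$ that are not good is at most $\alpha K/100$.

Let $u_I$ be the largest $u$ with $\phi_I(u)\le1/2$. If there is none, put $u_I=u_0$ and call $I$ *flat*. Jensen's inequality gives $\phi_I(u_I)\ge\phi_I(2u_I)^4\ge1/16$.

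Let $I$ be good, and let $y$ be the maximizer for $\phi_I(u_I)$. Then $|\phi_{I_j}(u_I)-\phi_I(u_I)|\le C\sqrt\gamma$, and $y$ is within $C\sqrt\gamma$ of optimal for each quarter. Let $y_j$ be the average of the $x_a$, $a\in I_j$, with weights proportional to $e^{-\|x_a-y\|_2^2/u_I^2}$. By Jensen's inequality, replacing $y$ by $y_j$ multiplies the objective for $I_j$ by at least $e^{\|y_j-y\|_2^2/u_I^2}$. For small $\gamma$, it follows that
$$\zeta_I:=y_2-y_4\qquad\text{satisfies}\qquad\|\zeta_I\|_2\le\varepsilon'u_I .$$
If $I$ is good and not flat, then $\phi_{I_3}(u_I)\le0.55$. So at least a quarter of the positions $i\in I_3$ satisfy $\|y_2-x_i\|_2\ge u_I/2$.

**Step 3. Planting a step.** We claim that at least $cN$ positions $i$ admit a random $\tilde\xi\in\mathcal P$, coupled with $\xi$, such that:

1. $\tilde\xi$ agrees with $\xi$ after $i$;
2. its entropy satisfies $H(\tilde\xi)\ge\log|\mathcal P|-CK$;
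3. with probability at least $c$, at least $cK$ good intervals $I$ satisfy $i\in I_3$ and $\zeta_I(\tilde\xi)\ge\zeta_I(\xi)+cu_I$.

Suppose first that a uniform position lies in at least $\alpha K/100$ good non-flat intervals on average. Then $cN$ positions $i$ have at least $cK$ good intervals with $i\in I_3$ and $\|Y_I\|_2\ge u_I/2$, where $Y_I=y_2-x_i$. Each $Y_I$ is an increasing function of $(S_a-S_i)_{a<i}$. By (A.2) and FKG, the event $\mathcal A$ that all these $Y_I$ are at least $cu_I$ has probability at least $c^K$.

Write $\xi=(\xi_L,\xi_R)$, split after $i$. Let $\xi_L'$ have the law of $\xi_L$ given $\mathcal A$. By FKG, we can couple it with $\xi_L$ so that its suffix sums are no larger. Take it conditionally independent of $\xi_R$ given $\xi_L$. Since all constraints are upper bounds on intervals, $\tilde\xi=(\xi_L',\xi_R)$ lies in $\mathcal P$. Moreover,
$$H(\tilde\xi)\ge H(\xi_L')+H(\xi_R\mid\xi_L)\ge\log\frac{|\mathcal P|\,\nu(\mathcal A)}{|\mathcal P_i|}+\mathbb E\log n_i\ge\log|\mathcal P|-CK .$$
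Finally, $\zeta_I(\tilde\xi)-\zeta_I(\xi)=Y_I(\xi_L')-Y_I(\xi_L)$. This is at least $cu_I$ whenever $Y_I(\xi_L)\le0$, so (A.2) gives property 3.

In the remaining case, all but a fraction $\alpha/4$ of the positions $i$ have at least $K/10$ good flat intervals with $i-K,i\in I_3$. At least a fraction $\alpha/3$ of the positions satisfy $\mathbb E(S_i-S_{i-K})\ge\alpha K/2$. For a position with both properties, obtain $\tilde\xi$ by setting the bits in $(i-K,i]$ to zero. This loses at most $K\log2$ of entropy. With probability at least $\alpha/4$, it raises each of these $\zeta_I$ by at least $\alpha K/4\ge u_0$. The claim is proved.

**Step 4. Interpolation and counting.** Fix such a position $i$. All sums below are over good intervals containing $i$. The convex set
$$U=\Big\{\sum|\zeta_I|/u_I\le\sqrt{\varepsilon'}K\Big\}$$
has probability at least $1-\sqrt{\varepsilon'}$. If $i\in I_1$, then $\zeta_I$ depends only on bits after $i$. So with probability at least $c/2$, the configuration $\tilde\xi$ lies in one of the convex sets
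$$V_{\mathcal J}=\Big\{\sum_{I\in\mathcal J}(c-\zeta_I/u_I)^++\sum_{I:\,i\in I_1}|\zeta_I|/u_I\le\sqrt{\varepsilon'}K\Big\}.$$
Here $\mathcal J$ ranges over families of at least $cK$ good intervals with $i\in I_3$. There are at most $2^K$ such families. By property 2 and the entropy inequality, one of them has $\nu(V_{\mathcal J})\ge e^{-CK}$.

By (A.1), with probability at least $\frac12e^{-C\beta K}$,
$$\sum_{I\in\mathcal J}(\beta c-\zeta_I/u_I)^++\sum_{I:\,i\in I_1}|\zeta_I|/u_I\le(\sqrt{\varepsilon'}+2/u_0)K .$$
Call a good interval *marked* if $\zeta_I\ge\beta cu_I/2$. For small $\varepsilon'$ and large $u_0$, the last display implies
$$\#\{\text{marked }I:i\in I_3\}-\#\{\text{marked }I:i\in I_1\}\ge cK/2 .$$

For a fixed configuration and uniform $i$, the left side is the final value of a martingale with $K$ increments bounded by $1$. By Azuma's inequality, the bound holds for at most a fraction $e^{-c^2K/8}$ of the positions. Averaging over $i$ gives $\frac c2e^{-C\beta K}\le e^{-c^2K/8}$. This is false for large $K$ if $C\beta<c^2/8$. $\square$
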